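\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\hExt}{\widehat{\operatorname{Ext}}{}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cM}{{\cal M}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bb}{{\bf b}}
\newcommand{\ot}{\otimes}
\newcommand{\pr}[2]{\langle #1,#2^{\vee}\rangle}
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{exa}[theo]{Example}
\title{A localization theorem for Ext--groups of strict polynomial functors and reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We deform the derived category of representations of a reductive group in good characteristic along the Casimir operator. On each block the generic fibre is described by the 2--periodic derived category of a Levi subgroup. For strict polynomial functors, in every characteristic $p$, this turns the $p$--quotient of Young diagrams into an equivalence of categories. It gives lower bounds for Ext--groups between Schur functors, Frobenius twists of any height, and simple functors.
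\end{abstract}

\section{Introduction}
Ext--groups with a Frobenius twisted argument in the category $\cP_n$ of strict polynomial functors show two regularities. The first is Poincar\'e duality, which Cha\l upnik explained in [C3]. The second is that the known answers are governed by $p$--quotients of Young diagrams. For characters this is a theorem of Littlewood [Li]. For Ext--groups it was found in special cases in [C1], and it was one of the motivations for [C2].

We show that the second regularity also has a geometric form: it is a localization theorem, analogous to that for a circle action. The role of the circle is played by the Casimir operator, which defines a deformation of the derived category over a polynomial ring $k[\sigma]$. We write $\cM(G)$ for the category obtained by inverting $\sigma$, and $\hExt^*$ for its morphisms. The dimension of $\hExt^*$ never exceeds that of $\Ext^*$.

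The key step (Theorem~3.1) is that Bott's theorem, which fails in characteristic $p$, holds in $\cM(G)$ for every simple reflection that is non--singular mod $p$. From it we deduce the main result (Theorem~4.1). For a reductive group $G$ satisfying the usual restrictions on $p$, and for each class $\bb$ of weights mod $p$, there is an equivalence
\[\cM_{\bb}(G)\simeq\cD^{per}(L),\]
where $L$ is the Levi subgroup attached to $\bb$. Up to shift it sends Weyl modules to Weyl modules and induced modules to induced modules. It turns tensoring with a Frobenius twist into tensoring with a restriction to $L$.

For $GL_N$ there is no restriction on $p$. The equivalence then sends the Schur functor $S_\lambda$ to the product of the Schur functors of its $p$--quotient $(\lambda^0,\dots,\lambda^{p-1})$. In particular (Theorem~5.1),
\[\hExt^*(S_\lambda,S_\mu)\simeq\bigotimes_j\Ext^*(S_{\lambda^j},S_{\mu^j}),\qquad
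\hExt^*(Y^{(1)},S_\lambda)\simeq\Ext^*\Big(Y,\bigotimes_jS_{\lambda^j}\Big).\]
The first formula holds for all diagrams with a common $p$--core. The second holds for every functor $Y$ and every $\lambda$ with empty $p$--core. For ordinary Ext--groups we obtain lower bounds, not a complete computation. They apply to twists of any height (Cor.~5.2) and to the groups between simple functors singled out in [C3] (Cor.~5.4, Cor.~5.5). The last corollary shows that one inequality in the Kazhdan--Lusztig formula for the total dimension of Ext between simples needs no hypothesis on their characters.

Several ideas come from elsewhere. Our complexes are the systems of higher homotopies of Shamash and Eisenbud [Ei], so $\cM(G)$ is a category of matrix factorizations. For compact groups and loop groups, matrix factorizations were related to representations in [FT]. Deformations which generically reduce a block to a smaller root system are basic in [So, AJS], and were compared with equivariant cohomology in [BLPPW]. A different fixed point theorem for modular representations is used in [RW]. For special large cores the $p$--quotient has a categorical meaning through Rouquier blocks [CT, Tu]. Section~6 says more about the geometry.

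\section{The Casimir deformation}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $G$ be a connected reductive group over $k$ with simply connected derived group. We follow the notation of [Ja]. Thus $T\subset B$ are a maximal torus and the Borel subgroup of negative roots, $X$ is the weight lattice, $R\supset R^+$ are the roots and positive roots, $W$ is the Weyl group and $G_1$ is the Frobenius kernel. We fix $\rho\in X$ with $\pr\rho\alpha=1$ for all simple $\alpha$, and put $w\cdot\lambda=w(\lambda+\rho)-\rho$. Weyl and induced modules are denoted by $\Delta(\lambda)$ and $\nabla(\lambda)$. All modules are rational. We assume throughout:
\[\mbox{\em $p$ is good for $R$, and $X/\ZZ R$ has no $p$--torsion.}\]
This holds for products of general linear groups and every $p$. It also holds for simply connected simple groups in very good characteristic.

Choose a $W$--invariant scalar product on $X\ot\mathbb{Q}$ such that the numbers $d_\alpha=(\alpha,\alpha)/2$, $\alpha\in R$, are integers prime to $p$. After subtracting from $(x,x)/2$ a suitable constant on each coset of $\ZZ R$, we get a $W$--invariant function $q:X\to\ZZ$ with
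\begin{equation}\label{q}
q(x+m\alpha)-q(x)=d_\alpha m\,(\pr x\alpha+m).
\end{equation}
Let $X_\alpha$ be the Chevalley root vectors. On a vector $v$ of weight $\mu$ put
\[\Omega v=\sum_{\alpha\in R^+}d_\alpha X_{-\alpha}X_\alpha v+q(\mu+\rho)v.\]
Over $\mathbb{Q}$ this is half of the Casimir operator, plus a scalar depending on $\mu+\ZZ R$. Hence $\Omega$ is an endomorphism of every torsion--free $G_{\ZZ}$--module, and therefore of $k[G]$. If $H$ is a subgroup scheme with $G_1T\subset H\subset G$, every $H$--module is a subquotient of a sum of copies of $k[G]$. So $\Omega$ is a natural endomorphism of $H$--modules. It is locally finite, and we denote by $z$ its nilpotent part. For a Levi subgroup we define $\Omega$ and $z$ using the same $\rho$, $d_\alpha$ and $q$.

Simple, Weyl and induced modules have only scalar endomorphisms, so $z$ kills them. Moreover, for a $G$--module $Y$,
\begin{equation}\label{tw}
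z_{M\ot Y^{(1)}}=z_M\ot 1.
\end{equation}
To see this we may assume that the weights of $M$ lie in one coset of $\ZZ R$, and likewise for $Y$. The $X_\alpha$ kill $Y^{(1)}$. By (\ref{q}), the residue of $q(x+p\nu)-q(x)$ mod $p$ depends only on the cosets of $x$ and $\nu$. Thus $\Omega$ differs from $\Omega_M\ot1$ by a scalar.

Now let $z$ be any natural endomorphism of the modules over an affine group scheme $H$, and let $\sigma$ be a variable of degree 2. A {\em $z$--complex} is a bounded below graded $H$--module $M$ with $H$--maps $d_i$ of degree $1-2i$, $i\geq0$, such that
\[D=\sum_i d_i\sigma^i\quad\mbox{satisfies}\quad D^2=\sigma z.\]
We call $(M,d_0)$ the underlying complex. A module killed by $z$ is a $z$--complex with $D=0$. The spaces
\[\Hom_\sigma^n(M,N)=\prod_{i\geq0}\Hom_H^{n-2i}(M,N)\,\sigma^i\]
form a complex with differential $f\mapsto Df-(-1)^nfD$. Shifts and cones are given by the usual formulas, so the homotopy category is triangulated. A closed $f=\sum f_i\sigma^i$ of degree 0 is called a quasi--isomorphism if $f_0$ is one.

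\begin{lem}
If a $z$--complex $J$ has injective terms, then $\Hom_\sigma(-,J)$ preserves quasi--isomorphisms. Every $z$--complex $N$ admits a quasi--isomorphism $N\to J$ to such a $J$.
\end{lem}
{\bf Proof:} If $(M,d_0)$ is acyclic, the $\sigma$--adic filtration of $\Hom_\sigma(M,J)$ is complete and has acyclic quotients. This gives the first claim.

For the second, start with an injective resolution $f_0:(N,d_0)\to(J,d_0)$. Suppose that for some $n\geq1$ we have $D'=\sum_{i<n}d_i\sigma^i$ on $J$ and $f=\sum_{i<n}f_i\sigma^i$ with
\[D'^2-\sigma z\equiv a\sigma^n,\qquad D'f-fD\equiv b\sigma^n\pmod{\sigma^{n+1}}.\]
Then $a$ commutes with $d_0$. The identity
\[D'(D'f-fD)+(D'f-fD)D=(D'^2-\sigma z)f\]
gives $af_0=d_0b+bd_0$. Since $f_0^*:\Hom_H(J,J)\to\Hom_H(N,J)$ is a quasi--isomorphism, there is $d_n$ with $d_0d_n+d_nd_0=-a$. Now $b+d_nf_0$ is a cycle. After changing $d_n$ by a cycle it becomes a boundary $f_nd_0-d_0f_n$. Adding $d_n\sigma^n$ to $D'$ and $f_n\sigma^n$ to $f$ completes the inductive step.\qed

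Let $\cD(H,z)$ be the category of $z$--complexes with finite dimensional total cohomology, with quasi--isomorphisms inverted. By Lemma~2.1 its graded morphisms are the $k[\sigma]$--modules $\Ext^*_\sigma(M,N)=H^*\Hom_\sigma(M,J)$. Reduction mod $\sigma$ gives an exact sequence
\begin{equation}\label{les}
\cdots\to\Ext_\sigma^{s-2}(M,N)\stackrel{\sigma}{\to}\Ext^s_\sigma(M,N)\to\Ext^s_H(M,N)\to\Ext_\sigma^{s-1}(M,N)\to\cdots
\end{equation}

Short exact sequences give distinguished triangles. The truncations $\tau_{\leq n}M$ are stable under $D$, because $d_i$ lowers degrees for $i>0$. The cohomology of $M$ is killed by $z=d_0d_1+d_1d_0$. If it is concentrated in degree $n$, then $M\leftarrow\tau_{\leq n}M\to H^n(M)[-n]$ are quasi--isomorphisms of $z$--complexes. It follows that the simple modules generate $\cD(H,z)$ as a triangulated category.

Let $\cM(H,z)$ be obtained from $\cD(H,z)$ by inverting $\sigma$ in the graded morphisms. It is triangulated, since every morphism is of the form $\sigma^{-m}f$ and $f$ has a cone. In it $[2]\simeq\mathrm{id}$, and we denote its graded morphisms by $\hExt^\epsilon$, $\epsilon\in\ZZ/2$. We need two cases:
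\[\cM(G):=\cM(G,z)\ \mbox{ for the nilpotent part $z$ of $\Omega$},\qquad \cD^{per}(G):=\cM(G,0).\]
When $z=0$, a module has a resolution with $D=d_0$. So for modules the morphisms of degree $\epsilon$ in $\cD^{per}(G)$ are $\bigoplus_{s\equiv\epsilon}\Ext^s_G(M,N)$. This is the 2--periodic derived category.

A left exact $k$--linear functor $F$ with $F(z)=z$ can be applied termwise to $z$--complexes. By Lemma~2.1 it has a derived functor $RF$, which is the usual one on underlying complexes. In particular $RF$ can be computed on any $z$--complex with $F$--acyclic terms. It is $k[\sigma]$--linear, so it descends to the categories $\cM$ whenever it preserves finiteness of cohomology. By (\ref{tw}) this applies to $-\ot Y^{(1)}$ for finite dimensional $Y$.

\begin{lem}
For $M,N\in\cD(G,z)$ the $k[\sigma]$--module $\Ext^*_\sigma(M,N)$ is finitely generated, and
\[\dim\hExt^\epsilon(M,N)\leq\sum_{s\equiv\epsilon}\dim\Ext^s_G(M,N).\]
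The groups $\hExt^*(M,N)$ and $\Ext_G^*(M,N)$ have the same Euler characteristic.
\end{lem}
{\bf Proof:} Replacing $M$ by a bounded truncation, we see that $\Ext^*_\sigma(M,N)$ is bounded below. By (\ref{les}) its quotient by $\sigma$ embeds in $\Ext^*_G(M,N)$, which is finite dimensional [Ja, II.4.7, II.4.10]. So it is a finite sum of cyclic graded modules. A free summand contributes one dimension to $\hExt^*$ and one to $\Ext^*_G$, in the same parity. A torsion summand contributes nothing to $\hExt^*$, and one dimension of each parity to $\Ext^*_G$.\qed

For example, $\Ext^*_G(\Delta(\lambda),\nabla(\mu))$ vanishes for $\lambda\neq\mu$, and for $\lambda=\mu$ it is spanned by the canonical map [Ja, II.4.13]. By the proof above,
\begin{equation}\label{dual}
\mbox{the same is true for }\hExt^*(\Delta(\lambda),\nabla(\mu)).
\end{equation}
The next lemma shows that $\cM(G)$ sees the Casimir eigenvalues mod $p^2$.

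\begin{lem}
Let $M\in\{\Delta(\lambda),\nabla(\lambda)\}$ and $N\in\{\Delta(\mu),\nabla(\mu)\}$. Put $a=q(\lambda+\rho)$ and $b=q(\mu+\rho)$. If $a-b$ is divisible by $p$ but not by $p^2$, then $\hExt^*(M,N)=0$.
\end{lem}
{\bf Proof:} The modules $M,N$ come from $G_O$--lattices $\tilde M,\tilde N$ over $O=\ZZ_{(p)}$, on which $\Omega$ acts by $a$ and $b$. Let $\tilde N\to\tilde J$ be the standard resolution, with $\tilde J^s=\tilde N\ot O[G]^{\ot(s+1)}$ [Ja, I.4.15]. It is split exact over $O$, and its terms are induced from free modules over the trivial subgroup. Hence $\Hom_G(\tilde J,\tilde J)\to\Hom_G(\tilde N,\tilde J)$ is a quasi--isomorphism. The induction in Lemma~2.1 therefore produces $D$ on $\tilde J$ with $D^2=\sigma(\Omega-b)$, together with a quasi--isomorphism from $\tilde N$.

Let $J$ be the generalized eigenspace of $\Omega$ in $k\ot\tilde J$ for the eigenvalue $b$. It is a $z$--complex with injective terms which resolves $N$, and every map from $M$ to $k\ot\tilde J$ lands in it. Thus $\hExt^*(M,N)$ is computed by $k\ot C$, where
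\[C=\Hom_G(\tilde M,\tilde J)[\sigma^{\pm1}].\]
The module $C$ is torsion--free, and on it $D^2=\sigma(a-b)=pu\sigma$ with $u\in O^\times$. If $Dx=py$, then $pu\sigma x=pDy$, and so $x=D(u^{-1}\sigma^{-1}y)$. Hence $C/pC$ is acyclic.\qed

\section{Bott's theorem}
We first lift parabolic induction to $z$--complexes. Let $P=LU\supset B$ be a parabolic subgroup, with Levi factor $L\supset T$ and unipotent radical $U$. For $L_1T\subset H\subset L$ and an $H$--module $N$, on which we let $U$ act trivially, put
\[Z(N)=\ind_{HU}^{G_1HU}N.\]
The functor $Z$ is exact, since the quotient scheme is finite [Ja, I.5.13].

We claim that $Z(z)=z$. The evaluation map $Z(N)\to N$ is $HU$--linear, and $X_{-\alpha}$ kills $N$ when $\alpha\in R^+$ is not a root of $L$. So evaluation intertwines the operators $\Omega$ for $G$ and for $L$, and hence their nilpotent parts. The claim follows by Frobenius reciprocity. For the same reason, induction between two subgroups of $G$ containing $G_1T$ commutes with $z$. Taking $H=L$ we get a functor
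\[I_L^G=R\ind_{G_1P}^G\circ Z:\cD(L,z)\longrightarrow\cD(G,z),\]
which is $R\ind_P^G$ on underlying complexes.

For $\lambda\in X$ put $H_G(\lambda)=I_T^G(k_\lambda)$. Let $w_0$ be the longest element of $W$. For dominant $\lambda$, Kempf's theorem and Serre duality [Ja, II.4.5, II.4.2] give
\begin{equation}\label{kempf}
H_G(\lambda)\simeq\nabla(\lambda),\qquad H_G(w_0\cdot\lambda)\simeq\Delta(\lambda)[-|R^+|].
\end{equation}

\begin{theo}
Let $\lambda\in X$, and let $\alpha$ be a simple root such that $p$ does not divide $\pr{\lambda+\rho}\alpha$. Then in $\cM(G)$ we have
\[H_G(s_\alpha\cdot\lambda)\simeq H_G(\lambda)[1].\]
\end{theo}
{\bf Proof:} We reduce to rank one by induction in stages.

\begin{lem}
For every standard Levi subgroup $L$ we have $I_L^G(H_L(\lambda))\simeq H_G(\lambda)$.
\end{lem}
{\bf Proof of the Lemma:} Put $B_L=B\cap L$ and $H=L_1B_L$, so that $G_1HU=G_1B$. Let $J$ be a $z$--complex of injective $H$--modules resolving $\ind_{B_L}^Hk_\lambda$. Then $H_L(\lambda)=\ind_H^LJ$.

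Inflation along $U$ commutes with derived induction [Ja, I.6.11]. Hence $Z(J)$ resolves $\ind_B^{G_1B}k_\lambda$. Moreover, for any $H$--module $N$ there are natural isomorphisms
\[R^s\ind_{G_1B}^{G_1P}Z(N)\simeq R^s\ind_{HU}^{G_1P}N\simeq Z(R^s\ind_H^LN).\]
So the terms of $Z(J)$ are acyclic for $\ind_{G_1B}^{G_1P}$, and as $z$--complexes
\[R\ind_{G_1B}^{G_1P}\big(\ind_B^{G_1B}k_\lambda\big)\simeq Z(H_L(\lambda)).\]
Now apply $R\ind_{G_1P}^G$, and use that induction preserves injectives.\qed

By the lemma we may assume that $R^+=\{\alpha\}$. By symmetry and 2--periodicity we may assume that $m=\pr{\lambda+\rho}\alpha$ is positive. In view of (\ref{kempf}) we must show that
\[\Delta(\lambda)\simeq\nabla(\lambda)\quad\mbox{in }\cM(G).\]
If $m<p$, both modules are simple. So it suffices to deduce the statement for $\lambda'=\lambda+p\rho$ from the statement for $\lambda$.

Let $V=\nabla(\rho)$. It is simple, with weights $\rho$ and $\rho-\alpha$. There is an exact sequence of $B$--modules
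\[0\to k_{\lambda'-p\alpha}\to k_\lambda\ot V^{(1)}\to k_{\lambda'}\to0.\]
We have $\pr{\lambda'-p\alpha+\rho}\alpha=m-p\neq0$. Let $\mu$ be the dominant weight in $W\cdot(\lambda'-p\alpha)$. Inducing to $G$ we get exact sequences
\[\begin{array}{ll}
0\to\nabla(\mu)\to\nabla(\lambda)\ot V^{(1)}\to\nabla(\lambda')\to0&\mbox{if }m>p,\\[1mm]
0\to\nabla(\lambda)\ot V^{(1)}\to\nabla(\lambda')\to\Delta(\mu)\to0&\mbox{if }m<p.
\end{array}\]
Contravariant duality gives the analogous sequences for $\Delta(\lambda)\ot V^{(1)}$. All the terms are killed by $z$, so we obtain triangles in $\cM(G)$.

By (\ref{q}) we have $q(\lambda'+\rho)-q(\mu+\rho)=d_\alpha pm$, which is divisible by $p$ exactly once. By Lemma~2.3 the triangles split:
\[\nabla(\lambda)\ot V^{(1)}\simeq\nabla(\lambda')\oplus A,\qquad \Delta(\lambda)\ot V^{(1)}\simeq\Delta(\lambda')\oplus A',\]
where $A$ and $A'$ are shifts of $\Delta(\mu)$ or $\nabla(\mu)$. The two left--hand sides are isomorphic by the inductive hypothesis. By Lemma~2.3 again, there are no non--zero morphisms in either direction between $\{\Delta(\lambda'),\nabla(\lambda')\}$ and $\{A,A'\}$. So the isomorphism is diagonal, and $\Delta(\lambda')\simeq\nabla(\lambda')$.\qed

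\noindent{\bf Remark:} In the ordinary derived category the isomorphism of Theorem~3.1 is available, with the appropriate shift, for $|\pr{\lambda+\rho}\alpha|\leq p$ [Ja, II.5.4]. In general it fails there already for $SL_2$.

\section{Localization}
Let $\bb$ be a $W$--orbit in $X/pX$, and let $\Lambda_\bb$ be the set of dominant $\lambda$ such that $\lambda+\rho$ reduces into $\bb$. By the linkage principle [Ja, II.6.17], $\Lambda_\bb$ is a union of blocks. Let $\cM_\bb(G)$ be the triangulated subcategory generated by the simple modules with highest weights in $\Lambda_\bb$. It is also generated by the corresponding modules $\Delta(\lambda)$, and by the $\nabla(\lambda)$. By Lemma~2.2, $\cM(G)$ is the direct sum of the $\cM_\bb(G)$.

For $\xi\in X$ representing an element of $\bb$, put
\[R_\xi=\{\alpha\in R:\ \pr\xi\alpha\in p\ZZ\}.\]
As $p$ is good, $\ZZ R^\vee/\ZZ R_\xi^\vee$ has no $p$--torsion [SS, I.4]. Hence $R^\vee_\xi=R^\vee\cap\mathbb{Q}R^\vee_\xi$, so $R_\xi$ is conjugate to a subsystem spanned by simple roots [Bo, VI.1.7]. We choose $\xi$ so that $R_\xi$ is the root system $R_L$ of a standard Levi subgroup $L$. Since the derived group of $G$ is simply connected, we can change $\xi$ by an element of $pX$ so that $\pr\xi\alpha=p$ for the simple roots of $L$.

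For an $L$--dominant weight $\nu$ put $x_\nu=\xi+p\nu$. The number $\pr{x_\nu}\alpha$ is positive for $\alpha\in R_L^+$, and prime to $p$ for $\alpha\notin R_L$. In particular it is never zero. So there is a unique dominant weight $\lambda_\nu$ with $\lambda_\nu+\rho\in Wx_\nu$. Let $\ell(\nu)$ be the number of $\alpha\in R^+$ with $\pr{x_\nu}\alpha<0$.

\begin{theo}
The map $\nu\mapsto\lambda_\nu$ is a bijection from the set of $L$--dominant weights to $\Lambda_\bb$. There is an equivalence of triangulated categories
\[Q:\cM_\bb(G)\longrightarrow\cD^{per}(L)\]
such that:
\begin{enumerate}
\item $Q(\nabla(\lambda_\nu))\simeq\nabla_L(\nu)[\ell(\nu)]$ and $Q(\Delta(\lambda_\nu))\simeq\Delta_L(\nu)[\ell(\nu)]$;
\item $Q(M\ot Y^{(1)})\simeq Q(M)\ot Y$ for every $M\in\cM_\bb(G)$ and every finite dimensional $G$--module $Y$.
\end{enumerate}
\end{theo}
{\bf Proof:} {\em The bijection.} If $\lambda\in\Lambda_\bb$, some conjugate of $\lambda+\rho$ lies in $\xi+pX$. This coset is stable under the Weyl group $W_L$ of $L$, so we can take the conjugate strictly $L$--dominant. It is then of the form $x_\nu$.

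Suppose that $wx_\nu=x_{\nu'}$. Then $w\xi-\xi\in pX\cap\ZZ R=p\ZZ R$. So $w$ is the linear part of an element of $W\ltimes p\ZZ R$ which fixes $\xi$. The stabilizer of $\xi$ in this group is generated by reflections [Bo, V.3.3], and their linear parts lie in $W_L$. Hence $w\in W_L$ and $\nu=\nu'$.

\medskip\noindent{\em The functor.} We construct the inverse of $Q$. Let $St=\nabla_L(\xi-\rho)$. This is the Steinberg module of $L$, up to a character. By (\ref{tw}), $z$ kills $St\ot N^{(1)}$ for every $L$--module $N$. So we may define
\[\Phi:\cD^{per}(L)\longrightarrow\cM(G),\qquad\Phi(N)=I_L^G(St\ot N^{(1)}).\]
The Andersen--Haboush theorem [Ja, II.3.19] and its dual give
\[St\ot\nabla_L(\nu)^{(1)}\simeq\nabla_L(x_\nu-\rho),\qquad St\ot\Delta_L(\nu)^{(1)}\simeq\Delta_L(x_\nu-\rho).\]
Let $w_L$ be the longest element of $W_L$. By (\ref{kempf}) for $L$ and by Lemma~3.2,
\[\Phi(\nabla_L(\nu))\simeq H_G(x_\nu-\rho),\qquad\Phi(\Delta_L(\nu))\simeq H_G(w_Lx_\nu-\rho)[|R_L^+|].\]

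Exactly $\ell(\nu)$ of the numbers $\pr{x_\nu}\alpha$, $\alpha\in R^+$, are negative, and all of those are prime to $p$. Reflecting in a simple root with negative pairing changes the sign of that number and permutes the others. So $\ell(\nu)$ applications of Theorem~3.1 bring $x_\nu$ to $\lambda_\nu+\rho$.

The weight $w_Lx_\nu$ has negative pairing with $R_L^+$, and $w_L$ permutes $R^+\setminus R_L$. So exactly $|R^+|-|R_L^+|-\ell(\nu)$ of its pairings with positive roots are positive, and all of those are prime to $p$. This many applications of Theorem~3.1 bring it to $w_0(\lambda_\nu+\rho)$. By (\ref{kempf}) and 2--periodicity we conclude that
\begin{equation}\label{phi}
\Phi(\nabla_L(\nu))\simeq\nabla(\lambda_\nu)[\ell(\nu)],\qquad\Phi(\Delta_L(\nu))\simeq\Delta(\lambda_\nu)[\ell(\nu)].
\end{equation}

\medskip\noindent{\em The equivalence.} Consider the map induced by $\Phi$ on the graded morphisms from $\Delta_L(\nu)$ to $\nabla_L(\nu')$. By (\ref{dual}) and (\ref{phi}), its source and target are both zero if $\nu\neq\nu'$, and both one--dimensional if $\nu=\nu'$.

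Let $c:\Delta_L(\nu)\to\nabla_L(\nu)$ be the canonical map. Its cone lies in the subcategory generated by the $\nabla_L(\nu')$ with $\nu'<\nu$. Hence there are no non--zero morphisms of any degree from $\Phi(\Delta_L(\nu))$ to the cone of $\Phi(c)$. It follows that every morphism $\Phi(\Delta_L(\nu))\to\Phi(\nabla_L(\nu))$ factors through $\Phi(c)$, so $\Phi(c)\neq0$.

Thus $\Phi$ is bijective on graded morphisms from Weyl modules to induced modules. Each of these two families generates $\cD^{per}(L)$, so $\Phi$ is fully faithful. Its essential image is the triangulated subcategory generated by the $\nabla(\lambda_\nu)$, which is $\cM_\bb(G)$. We let $Q$ be its inverse. Part~1 is then (\ref{phi}).

\medskip\noindent{\em The twist.} We must show that $\Phi(N)\ot Y^{(1)}\simeq\Phi(N\ot Y)$. We may assume that the weights of $N$ lie in one coset of $\ZZ R_L$. Write $Y=\bigoplus_tY_t$, where $Y_t$ is the sum of the weight spaces in the coset $t\in X/\ZZ R_L$. As a $P$--module, $Y$ has a filtration whose quotients are the $Y_t$ with trivial action of $U$. By the tensor identity,
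\[\Phi(N)\ot Y^{(1)}\simeq R\ind_{G_1P}^G\ind_P^{G_1P}\big(St\ot N^{(1)}\ot Y^{(1)}\big).\]
So this object is an iterated extension of the objects $\Phi(N\ot Y_t)$. The $N\ot Y_t$ have distinct central characters, so they are mutually orthogonal in $\cD^{per}(L)$. Since $\Phi$ is fully faithful, the extension splits.\qed

\section{$p$--quotients in Ext--groups}
Let $W_\lambda$, $S_\lambda$, $F_\lambda\in\cP_n$ be the Weyl, Schur and simple functors with highest weight $\lambda$; thus $S_{(n)}=S^n$. We write $\dim\Ext^*$ for the total dimension. Fix a $p$--core $\gamma$ and an integer $w\geq 0$. Let $\cP_n^\gamma$ be the block of $\cP_n$, $n=|\gamma|+pw$, consisting of the diagrams with core $\gamma$. Let $\cP_w(p)$ be the category of strict polynomial functors of total degree $w$ in $p$ variables $V_0,\dots,V_{p-1}$.

We apply Theorem~4.1 to $G=GL_N$, with $N$ a large multiple of $p$ and $\rho=(N-1,\dots,1,0)$. The coordinates of $\lambda+\rho$ are the positions of the beads of $\lambda$ on the $p$--abacus [JK, 2.7]. Let $m_j$ be the number of beads of $\gamma$ on runner $j$, and let $\bb$ be the class of $\gamma+\rho$. Then we can take $L=\prod_jGL_{m_j}$, and for $\xi$ the concatenation of the sequences
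\[(j+p(m_j-1),\dots,j+p,j),\qquad 0\leq j<p.\]
For a diagram $\lambda$ with core $\gamma$ we have $\lambda=\lambda_\nu$, where $\nu=(\lambda^0,\dots,\lambda^{p-1})$ is, by definition, the $p$--quotient of $\lambda$.

Take $N\geq n$ so large that all $m_j\geq w$. Evaluation identifies $\cP_n$ with the polynomial $G$--modules of degree $n$, and $\cP_w(p)$ with the polynomial $L$--modules of degree $w$. It preserves Ext--groups ([FS, Cor.~3.13], [Ja, II.A.10]). Let $\cM\cP_n^\gamma\subset\cM(G)$ and $\cD^{per}\cP_w(p)\subset\cD^{per}(L)$ be the triangulated subcategories generated by the simple objects of $\cP_n^\gamma$ and $\cP_w(p)$.

\begin{theo}
For every $p$, $\gamma$ and $w$ there is an equivalence
\[Q:\cM\cP_n^\gamma\simeq\cD^{per}\cP_w(p).\]
Up to shift it sends $S_\lambda$ to $\bigotimes_jS_{\lambda^j}(V_j)$ and $W_\lambda$ to $\bigotimes_jW_{\lambda^j}(V_j)$. For $Y\in\cP_w$ it sends $S_\gamma\ot Y^{(1)}$ to $Y(V_0\oplus\dots\oplus V_{p-1})$, again up to shift. Consequently, for $\lambda,\mu$ in the block we have, up to a change of parity,
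\begin{align*}
\hExt^*(S_\lambda,S_\mu)&\simeq\bigotimes_j\Ext^*_{\cP}(S_{\lambda^j},S_{\mu^j}),\\
\hExt^*(S_\gamma\ot Y^{(1)},S_\lambda)&\simeq\Ext^*_{\cP_w}(Y,S_{\lambda^0}\ot\dots\ot S_{\lambda^{p-1}}).
\end{align*}
\end{theo}
{\bf Proof:} The two subcategories are generated by their induced modules, and Theorem~4.1 matches these. The core $\gamma$ corresponds to $\nu=0$, so the image of $S_\gamma\ot Y^{(1)}$ is given by part~2 of that theorem. The displayed formulas follow from the K\"unneth formula and from the adjunction between direct sum and diagonal [FFSS, Sect.~1].\qed

Since $L$ is again a product of general linear groups, the theorem can be iterated.

\begin{cor}
\begin{enumerate}
\item If $\lambda,\mu$ are diagrams of weight $n$ with the same $p$--core, then
\[\dim\Ext^*_{\cP_n}(S_\lambda,S_\mu)\geq\prod_j\dim\Ext^*_{\cP}(S_{\lambda^j},S_{\mu^j}).\]
\item Let $i\geq1$. Let $\lambda$ be a diagram of weight $p^id$ with empty $p^i$--core and with $p^i$--quotient $(\kappa^0,\dots,\kappa^{p^i-1})$. Then for every $Y\in\cP_d$
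\[\dim\Ext^*_{\cP_{p^id}}(Y^{(i)},S_\lambda)\geq\dim\Ext^*_{\cP_d}(Y,S_{\kappa^0}\ot\dots\ot S_{\kappa^{p^i-1}}).\]
\end{enumerate}
\end{cor}
{\bf Proof:} The first part follows from Theorem~5.1 and Lemma~2.2.

For the second, let $N$ be a large multiple of $p^i$. Let $L(a)\subset GL_N$ be the product of $p^a$ copies of $GL_{N/p^a}$. On the abacus one sees that $\lambda$ has empty $p^a$--core for $a\leq i$. One also sees that, up to order, the $p^{a+1}$--quotient consists of the $p$--quotients of the components of the $p^a$--quotient. Let $\nabla_a$ be the induced $L(a)$--module given by the $p^a$--quotient, in this iterated order. For $a<i$ it lies in the same class $\bb$ as the trivial module, and $Q$ sends the trivial module to a shift of the trivial module. Hence Theorem~4.1 and Lemma~2.2, applied to $L(a)$, give
\[\dim\Ext^*_{L(a)}(Y^{(i-a)},\nabla_a)\geq\dim\Ext^*_{L(a+1)}(Y^{(i-a-1)},\nabla_{a+1}).\]
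Combine these inequalities, and apply the adjunction between direct sum and diagonal to the last term.\qed

These bounds are not visible on characters.

\begin{exa}
Let $\lambda,\mu$ have any common $p$--core, and let $\lambda^j=(p)$ and $\mu^j=(p-1,1)$ for all $j$. Then $\Ext^*(S_\lambda,S_\mu)$ has Euler characteristic $0$ and dimension at least $2^p$.
\end{exa}
Indeed, the de Rham differential gives a non--zero map $S^p\to S_{(p-1,1)}$. Since the Euler characteristic is zero, each factor in Corollary~5.2 is at least 2.

We turn to simple functors. In [C3] the groups $\Ext^*(P^{(i)},F_\lambda)$ were shown to satisfy Poincar\'e duality when $P$ is a tensor power or a simple projective. For $i=1$ we can bound them from below without knowing the character of $F_\lambda$.

\begin{cor}
Let $\lambda$ be a diagram of weight $pd$ with empty $p$--core. For every projective $P\in\cP_d$,
\[\dim\Ext^*_{\cP_{pd}}(P^{(1)},F_\lambda)\geq\dim\Hom_{\cP_d}(P,F_{\lambda^0}\ot\dots\ot F_{\lambda^{p-1}}).\]
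In particular, the derived right adjoint ${\bf K}^r$ of the first Frobenius twist is non--zero on a simple functor exactly when its diagram has empty $p$--core.
\end{cor}
{\bf Proof:} By (\ref{dual}) the composite $W_\lambda\to F_\lambda\to S_\lambda$ is non--zero in $\cM(G)$. So, up to a shift and a non--zero scalar, $Q$ sends it to the canonical map
\[c:\bigotimes_jW_{\lambda^j}(V_j)\longrightarrow\bigotimes_jS_{\lambda^j}(V_j),\]
whose image is $\bigotimes_jF_{\lambda^j}(V_j)$. The functor $P'=P(V_0\oplus\dots\oplus V_{p-1})$ is projective in $\cP_d(p)$. Hence the rank of $\Hom(P',c)$ is the right--hand side of the inequality. By Theorem~5.1 this map factors through $\hExt^*(P^{(1)},F_\lambda)$, and Lemma~2.2 gives the bound.

The last claim follows by taking for $P$ a projective generator, since $P^{(1)}$ lies in the block with empty core.\qed

When the target of $Q$ is semisimple we get more. Call $\bb$ {\em regular} if $L=T$. Write $\chi(\kappa)$ for the character of $\nabla(\kappa)$.

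\begin{cor}
Let $M,N$ be simple $G$--modules in a regular class $\bb$, or simple functors in a block $\cP_n^\gamma$ with $w<p$. Let their characters be $\sum_\kappa a_\kappa\chi(\kappa)$ and $\sum_\kappa b_\kappa\chi(\kappa)$. Then
\[\dim\Ext^*(M,N)\geq\sum_\kappa|a_\kappa b_\kappa|.\]
In particular, let $|\mu|=d<p$, and let $\lambda$ have weight $pd$ and empty $p$--core. If $F_\lambda$ has character $\sum_\kappa b_\kappa\chi(\kappa)$, then
\[\dim\Ext^*_{\cP_{pd}}(F_\mu^{(1)},F_\lambda)\geq\sum_\kappa|b_\kappa|\,c^\mu_{\kappa^0,\dots,\kappa^{p-1}},\]
where $c^\mu_{\kappa^0,\dots,\kappa^{p-1}}$ is the Littlewood--Richardson coefficient of the $p$--quotient of $\kappa$.
\end{cor}
{\bf Proof:} The categories of $T$--modules and $\cP_w(p)$, $w<p$, are semisimple. By Theorems~4.1 and~5.1, the relevant $\nabla(\kappa)$ are therefore mutually orthogonal in $\cM(G)$, and their graded endomorphisms are scalars. Hence
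\[M\simeq\bigoplus_\kappa\Big(\nabla(\kappa)^{\oplus a'_\kappa}\oplus\nabla(\kappa)[1]^{\oplus a''_\kappa}\Big),\]
and likewise for $N$ with multiplicities $b'_\kappa,b''_\kappa$. The Euler characteristic of $\Ext^*(\Delta(\kappa),M)$ is $a_\kappa$. So $a'_\kappa-a''_\kappa=a_\kappa$ by (\ref{dual}) and Lemma~2.2, and similarly $b'_\kappa-b''_\kappa=b_\kappa$. Thus
\[\dim\Ext^*(M,N)\geq\dim\hExt^*(M,N)=\sum_\kappa(a'_\kappa+a''_\kappa)(b'_\kappa+b''_\kappa)\geq\sum_\kappa|a_\kappa b_\kappa|.\]
For $M=F_\mu^{(1)}$ the object $Q(M)$ is a shift of $F_\mu(V_0\oplus\dots\oplus V_{p-1})$. Hence $|a_\kappa|=c^\mu_{\kappa^0,\dots,\kappa^{p-1}}$.\qed

\noindent{\bf Remark:} If the block has a Kazhdan--Lusztig theory in the sense of Cline, Parshall and Scott, their formula [CPS] says that equality holds in Corollary~5.5. That hypothesis fails in general [Wi], while the inequality always holds.

Corollary~5.4 has no literal analogue for higher twists. For $p=2$ the diagram $(3,1)$ has empty 4--core. But $F_{(3,1)}=\Lambda^2\ot I^{(1)}$, where $I$ is the identity functor, and so $\Ext^*(I^{(2)},F_{(3,1)})=0$ by [FS, Th.~2.13].

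\section{Geometric picture}
This section is an interpretation, and nothing above depends on it.

Let a circle act on a compact manifold. Its equivariant cohomology is computed by the Cartan complex, with differential $d+\sigma\iota$. The square of this operator is $\sigma$ times the Lie derivative. The long exact sequence relating equivariant and ordinary cohomology has the form (\ref{les}). After inverting $\sigma$ one obtains the cohomology of the fixed locus, and the total Betti number of that locus is at most that of the manifold (see e.g.\ [GKM]). In our setting $z$ replaces the Lie derivative, and the representations of $L$ replace the sheaves on the fixed locus.

The simplest case is the algebra $\Ext^*_{\cP_p}(I^{(1)},I^{(1)})=k[e]/(e^p)$, with $e$ in degree 2 [FS]. This is the cohomology of $\mathbb{CP}^{p-1}$, and the duality of [C3] is its Poincar\'e duality. The algebra is concentrated in even degrees, so its deformation is free over $k[\sigma]$. By Theorem~5.1 the generic fibre is the endomorphism algebra $k^p$ of $V_0\oplus\dots\oplus V_{p-1}$. Thus the $p$ runners of the abacus play the role of the $p$ fixed points.

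The same picture fits the main theorem of [C3], by which the two adjoints of the Frobenius twist differ by an even shift. After localization the twist becomes $Y\mapsto Y(V_0\oplus\dots\oplus V_{p-1})$. Both adjoints of this functor are restriction to the diagonal.

For regular blocks and $p$ above the Coxeter number there is, under mild restrictions, an actual space. By the Finkelberg--Mirkovi\'c equivalence [BR], such a block is a category of perverse sheaves on an affine Grassmannian. There we expect the case $L=T$ of Theorem~4.1 to be localization for a circle with isolated fixed points. The blocks of $\cP_n$ are singular as blocks of $GL_N$, since $N>p$, and the proof given here needs no such model.

\end{document}
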